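\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\def\R{\mathbb R}
\def\e{\epsilon}
\def\p{\partial}
\def\so{\mathfrak{so}}
\def\Or{\mathsf{O}}
\def\cO{\mathcal O}
\def\II{\mathrm{II}}
\def\tr{\operatorname{tr}}
\def\Hom{\operatorname{Hom}}
\def\Ric{\operatorname{Ric}}
\def\diam{\operatorname{diam}}
\numberwithin{equation}{section}

\begin{document}
\title[The eigenvalue sphere theorem]{\bf The best constant in the eigenvalue sphere theorem tends to one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Croke, a closed $n$-manifold with sectional curvature $K\ge1$ is a topological sphere if its first eigenvalue is less than $c(n)\,n$, for some $c(n)>1$. In this paper we prove that the best such constant tends to $1$ as $n\to\infty$. Hence the theorem has no dimension-free version, even for simply connected manifolds. The proof constructs metrics with $K\ge 1$ and $\lambda_1=(1+o(1))n$ on the real, complex and quaternionic projective spaces.
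\end{abstract}

\section{Introduction}

This paper is concerned with how small the first nonzero eigenvalue $\lambda_1$ of the Laplacian can be on a positively curved manifold which is not a sphere. The subject starts with the estimate of Lichnerowicz \cite{Lic}, that $\lambda_1\ge n$ on a closed manifold $M^n$ with $\Ric\ge n-1$, and with the theorem of Obata \cite{Ob}, that equality characterizes the unit sphere. Under the assumption $K\ge1$ on the sectional curvature, almost equality still determines the topology. This was proved by Li and Zhong \cite{LZ} in dimensions two and three, by Li and Treibergs \cite{LT} in dimension four, and by Croke \cite{Cr} in all dimensions. Their result says that the constant
$$
c(n)\doteqdot\inf\left\{\frac{\lambda_1(M,g)}{n}\ :\ M^n \text{ is closed and not homeomorphic to } S^n,\ K_g\ge1\right\}
$$
is larger than $1$. By the examples of Anderson \cite{An}, a lower bound on the Ricci curvature would not suffice.

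These works leave open the size of $c(n)$, and in particular whether the sphere theorem holds with a constant independent of the dimension. The diameter sphere theorem of Grove and Shiohama \cite{GS}, combined with the inequality of B\'erard, Besson and Gallot \cite{BBG}, gives a lower bound for $c(n)-1$ which is exponentially small in $n$. The standard examples suggest a much larger gap. Normalized by $\min K=1$, the real, complex and quaternionic projective spaces have $\lambda_1=2(n+1)$, $2(n+2)$ and $2(n+4)$ respectively, and a K\"ahler manifold with $K\ge1$ has $\lambda_1\ge2(n-1)$ by another estimate of Lichnerowicz. We know of no earlier upper bound better than $c(n)\le 2+\frac2n$. Our main result shows that the gap disappears in high dimensions.

\begin{theorem}\label{main}
For every $\delta>0$ and every integer $q\ge2$ there exist $n_0$ and $K_0$ with the following property. Let $M$ be a real, complex or quaternionic projective space, or a spherical space form with $|\pi_1(M)|\le q$, of real dimension $n\ge n_0$. Then $M$ has a smooth metric with
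$$
1\le K\le K_0,\qquad \lambda_1\le(1+\delta)\,n,\qquad \diam\le\delta .
$$
\end{theorem}

\begin{corollary}\label{cor1}
$\lim_{n\to\infty}c(n)=1$. In particular there is no constant $c>1$ such that, in all dimensions, a closed simply connected manifold with $K\ge1$ and $\lambda_1<cn$ is a rational homology sphere.
\end{corollary}

The result also bears on recent work on spectral comparison. Colding and Minicozzi \cite{CM} asked whether $\Ric\ge n-1$ forces every eigenvalue to be at least the corresponding one of the unit sphere. For metrics on $S^n$, Milman \cite{Mi} conjectured that there is even a $1$-Lipschitz map from the unit sphere which preserves the normalized volume. For $n=2$ the first statement was proved by Lin, Wang and Xu \cite{LWX}, and the second by Aryan, Han and Zhu \cite{AHZ}, who also treat strictly convex hypersurfaces of $S^{n+1}$. For $n\ge3$ both fail under the Ricci bound \cite{Ar,LWX}. Theorem \ref{main} shows that their analogues for $\R P^n$ fail even when $K\ge1$, and already for the first eigenvalue.

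\begin{corollary}\label{cor2}
For every $\delta>0$ and all large $n$ there is a metric $g$ on $\R P^n$ with $K\ge1$ and $\lambda_1(g)<\frac{1+\delta}2\lambda_1(g_{\rm can})$. Any map from $(\R P^n,g_{\rm can})$ to $(\R P^n,g)$ which pushes forward the normalized volume to the normalized volume has Lipschitz constant at least $\sqrt{2/(1+\delta)}$.
\end{corollary}

The construction is motivated as follows. Suppose that $n$ is large and the volume of $M$ concentrates near a piece of a minimal hypersurface with unit normal $\nu$ and second fundamental form $\II$. Then the signed distance to the hypersurface has Rayleigh quotient close to $\Ric(\nu,\nu)+|\II|^2$. For a Clifford hypersurface in $\R P^n$ each term contributes about $n$. The second one cannot simply be decreased, because the hypersurface has flat planes, on which the Gauss equation must supply all of the curvature. We use a Cheeger deformation to give these planes curvature of another origin. This works only away from the orbits on which a certain $2\times2$ matrix is scalar, so we also move the concentration of the volume off those orbits. A local deformation then lowers $\Ric(\nu,\nu)$ almost to the smallest value allowed by $\min K$.

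The paper is arranged in the following way. Section 2 introduces families of invariant metrics whose curvature does not depend on the dimension, and estimates their first eigenvalue. In Section 3 we build a positively curved metric with a thin, nearly cylindrical neck. Its Cheeger deformation is studied in Section 4. Section 5 contains the local deformation, and Section 6 the proofs of the results above.

\section{Invariant metrics on spheres of large dimension}

We write $R(v,w)=R(v,w,w,v)$, so that $R(v,w)$ is the sectional curvature when $v,w$ are orthonormal. The coordinate formula for the curvature has the following consequence. Let $\alpha$ be a covector and $B$ a symmetric bilinear form at a point. If the $1$-jet of the metric is kept fixed and $-2\alpha_i\alpha_jB_{kl}$ is added to $\p_i\p_jg_{kl}$, then $R(v,w)$ increases by
\begin{equation}\label{jet}
B(\iota_\alpha,\iota_\alpha),\qquad\text{where }\ \iota_\alpha\doteqdot\alpha(v)w-\alpha(w)v .
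\end{equation}

Fix an integer $d\ge0$. For $N\ge6$ let $M_N$ be the unit sphere of $\R^N\oplus\R^d\oplus\R^N$. The group $\Or(N)\times\Or(d)$ acts on it, with $\Or(N)$ acting on both copies of $\R^N$. By a \emph{stable metric} $g$ we mean a sequence of $\Or(N)\times\Or(d)$-invariant metrics $g^N$ on $M_N$ such that $g^{N+1}$ restricts to $g^N$. Chains of this kind were used by Wilking \cite{Wi}. Sending the dimension to infinity to reach a weighted problem is also the approach of \cite{dD} to the hot spots problem.

\begin{lemma}\label{stable}
For a stable metric, the set of values of the sectional curvature of $g^N$ does not depend on $N$. Moreover, the $g^N$ are uniformly equivalent to the round metrics.
\end{lemma}

\begin{proof}
The submanifold $M_6\subset M_N$ is the fixed point set of $\Or(N-6)$, so it is totally geodesic. A point and two tangent vectors involve only six vectors of $\R^N$. Hence some element of $\Or(N)$ moves them into $TM_6$.
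\end{proof}

All curvature estimates may therefore be carried out on $M_6$. From now on, orbits are those of $\Or(N)$, and a vector is called horizontal if it is orthogonal to the orbit. Write the points of $M_N$ as
$$
p=\big(\sin(s+\tfrac\pi4)\,(x,\zeta),\ \cos(s+\tfrac\pi4)\,y\big),\qquad |s|\le\tfrac\pi4,
$$
with $(x,\zeta)\in S_+\doteqdot S^{N+d-1}$ and $y\in S_-\doteqdot S^{N-1}$. Put $\tau=\langle x,y\rangle$ and $z=(s,\tau,\zeta)$. We call $p$ \emph{regular} if $|s|<\frac\pi4$ and $x,y$ span a plane $\Pi$. The latter means that $\tau^2+|\zeta|^2<1$. On the regular set, $z$ is a submersion whose fibers are the orbits.

At a regular point the isotropy group is $\Or(\Pi^\perp)$, and $T_pM_N=Z\oplus W$. Here $Z$ is the fixed space of the isotropy group, and $W\cong\Pi^\perp\otimes\R^2$ consists of the variations of $x$ and $y$ in the directions of $\Pi^\perp$. This splitting is orthogonal for every invariant metric, and an invariant symmetric form on $W$ is given by a $2\times2$ matrix. Equip $\so(N)$ with $Q(X,Y)=-\frac12\tr(XY)$, and decompose
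$$
\so(N)=\R\xi_0\oplus\Hom(\Pi,\Pi^\perp)\oplus\so(\Pi^\perp),
$$
where $\xi_0$ is a unit generator of $\so(\Pi)$. Let $X^*$ denote the Killing field of $X\in\so(N)$. Then $\xi_0^*\in Z$, and $X\mapsto X^*$ maps $\Hom(\Pi,\Pi^\perp)$ isomorphically onto $W$. On this subspace $|X^*|^2=\tr(XPX^{T})$ for a positive definite $2\times2$ matrix $P$. We define
$$
\Psi\doteqdot\tfrac12\log\det P .
$$
This is a smooth function of $z$ which does not depend on $N$. For the round metric, $\det P$ is the Gram determinant of the two $\R^N$-components of $p$. So for every stable metric $\Psi\to-\infty$ at the boundary of the regular set.

The volume of a regular orbit is $|\xi_0^*|e^{(N-2)\Psi}$ times a constant depending on $N$. Neither $|\xi_0^*|$ nor the metric of the orbit space depends on $N$. Hence, for suitable constants $c_N$,
\begin{equation}\label{vol}
z_*\,dV_{g^N}=c_N\,e^{(N-6)\Psi}\,z_*\,dV_{g^6}.
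\end{equation}

\begin{lemma}\label{riccati}
Along the geodesic with horizontal initial vector $Y$ at a regular point,
$$
\Psi''(0)=-\tr\big(R_Y+S_Y^2\big).
$$
Here $R_Y$ and $S_Y$ are the symmetric $2\times2$ matrices which represent on $W$ the Jacobi operator $R(\cdot,Y)Y$ and the shape operator of the orbit in the direction $Y$.
\end{lemma}

\begin{proof}
The geodesic remains horizontal and is fixed by $\Or(\Pi^\perp)$, so $W$ is parallel along it. The fields $X^*$ with $X\in\Hom(\Pi,\Pi^\perp)$ are Jacobi fields spanning $W$. In a parallel frame they are described by a $2\times2$ matrix $J$ with $J'=SJ$ and $\Psi=\log|\det J|$. Thus $\Psi'=\tr S$, and the Riccati equation $S'+S^2+R=0$ gives the claim.
\end{proof}

Consider now subgroups $H_N\subset\Or(N)\times\Or(d)$ acting freely on $M_N$, for $N$ in an unbounded set. We assume that either all $H_N$ are finite, or they are the unit scalars of $\mathbb K=\mathbb C$ or $\mathbb H$. In the second case $N$ and $d$ are multiples of $\dim_\R\mathbb K$.

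\begin{lemma}\label{laplace}
Let $g$ be a stable metric for which $\Psi$ has a unique maximum point $z_0=(0,\tau_0,0)$. Assume that this maximum is nondegenerate and that $|ds|=1$ at $z_0$. Then
$$
\limsup_{N\to\infty}\frac{\lambda_1(M_N/H_N)}{N}\le-\Psi_{ss}(z_0).
$$
\end{lemma}

\begin{proof}
The function $s$ descends to the quotient, and it is Lipschitz uniformly in $N$. Give $M_N$ its normalized volume, and let $\mathcal H=-D^2\Psi(z_0)$. By (\ref{vol}) and Laplace's method, $\sqrt N(z-z_0)$ converges, with all its moments, to a centered Gaussian vector with covariance $\mathcal H^{-1}$. Therefore the mean of $|ds|^2$ tends to $1$, while
$$
N\operatorname{Var}(s)\to(\mathcal H^{-1})_{ss}\ge\frac1{\mathcal H_{ss}} .
$$
For finite $H_N$ the lemma follows by using $s$ in the Rayleigh quotient.

In the remaining case the integrals acquire the weight $1/V$, where $V(p)$ is the volume of $H_N\cdot p$. A $\mathbb K$-unitary map of $\R^N$ commutes with $H_N$, and a suitable one moves $p$ into $M_8$. Hence $V$ is a positive continuous function, independent of $N$, of the $\R^d$-component of $p$ and of the $\mathbb K$-Hermitian Gram matrix of its two $\R^N$-components. These variables range over a compact set. For an orthogonal complex structure $J$ on $\R^N$, the $\Or(N)$-invariance of the measure shows that the mean of $\langle Jx,y\rangle^2$ is at most $\frac1{N-1}$. Since also $z\to z_0$ in probability, $V$ tends in probability to a positive constant. As $1/V$ is bounded and the moments of $\sqrt N s$ are bounded, the weight does not affect the limits above.
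\end{proof}

\section{A positively curved metric with a thin neck}

Let $0<\e\le\frac1{10}$ and $0<\eta\le\frac1{100}$, and put $\omega=\e^2\eta^2/300$. In the rest of the paper $C$ denotes constants which depend only on $d$.

Choose a smooth nonincreasing function $\theta$ which equals $1$ on $(-\infty,\omega]$ and $0$ on $[2\omega,\infty)$. Define $\phi$ on $[-\frac\pi4,\frac\pi4]$ by requiring that $\phi(r)=\sin(r+\frac\pi4)$ for $r\le\omega$ and that
$$
\frac{\phi'}{\phi}=\sigma\doteqdot\theta\sigma_0+(1-\theta)\sigma_1,\qquad \sigma_0=\tan(\tfrac\pi4-r),\qquad\sigma_1=\e(\tfrac\pi4-r).
$$
In the open interval $0<\sigma_1\le\sigma\le\sigma_0$, and so $\phi\le\sin(r+\frac\pi4)$. We have $-\sigma'=k+\ell$, where
$$
k=-\theta'(\sigma_0-\sigma_1)\ge0,\qquad \ell=\theta(1+\sigma_0^2)+(1-\theta)\e>0 .
$$
In particular $\log\phi$ is increasing and concave. We also have
\begin{equation}\label{warp}
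\ell-\sigma^2\ge\frac\e2,\qquad \phi^{-2}-\sigma^2\ge1,\qquad\sigma(r)\sigma(-r)\ge\frac\e2 .
\end{equation}
The first inequality follows from $\sigma^2\le\theta\sigma_0^2+(1-\theta)\sigma_1^2$, since $\sigma_1\le\e$ where $\theta<1$. The second follows from the upper bounds for $\phi$ and $\sigma$. For the third, the left hand side is at least $\e u\cot u$ with $u=\frac\pi4-|r|$.

Fix a smooth function $\chi(s)$ with values in $[0,1]$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $(-\frac14,\frac14)$. Let $g_\pm$ be the unit round metrics of $S_\pm$, and define
\begin{equation}\label{metric}
g=ds^2+\phi(f_+)^2g_++\phi(f_-)^2g_-,\qquad f_\pm=\pm s+\eta\chi(s)\,b,\qquad b=\tau-2\tau^2-|\zeta|^2 .
\end{equation}
Near $s=\pm\frac\pi4$, with $u=\frac\pi4-|s|$, the warping functions are $\sin u$ and a constant multiple of $e^{-\e u^2/2}$. Hence $g$ is a smooth stable metric. We abbreviate $\phi_\pm=\phi(f_\pm)$, and we write $v_\pm$ for the component of a vector $v$ tangent to $S_\pm$.

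The \emph{neck} is the compact set $U=\{f_+\ge\omega,\ f_-\ge\omega\}$. On it $|s|+\omega\le\eta\chi b$. So $b>0$ there, which gives
\begin{equation}\label{neck}
0<\tau<\tfrac12,\qquad|\zeta|^2\le\tau,\qquad|s|\le\eta\tau\qquad\text{on }U.
\end{equation}
In particular $U$ consists of regular points.

\begin{proposition}\label{initial}
If $\eta$ is small enough in terms of $\e$ and $d$, then $K_g\ge\frac\e4$ outside $U$. On $U$, for all orthonormal $v,w$,
\begin{equation}\label{onU}
R(v,w)\ge\frac{\e^2}8+\frac12|v_+\wedge w_+|^2 .
\end{equation}
\end{proposition}

\begin{proof}
For $|s|\ge\frac14$ the metric is a doubly warped product. The eigenvalues of its curvature operator on $\p_s\wedge TS_\pm$, on $\wedge^2TS_\pm$ and on $TS_+\wedge TS_-$ are respectively
\begin{equation}\label{eig}
(k+\ell-\sigma^2)(f_\pm),\qquad(\phi^{-2}-\sigma^2)(f_\pm),\qquad\sigma(f_+)\sigma(f_-).
\end{equation}
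By (\ref{warp}) they are all at least $\frac\e2$.

Now let $|s|\le\frac14$. Since $|b|\le3$, we have $|f_\pm|\le0.28$. The only quantity in the $2$-jet of $g$ which is not bounded independently of $\e$ and $\eta$ is $k$. Separating its contribution by (\ref{jet}), we obtain
$$
R(v,w)=\sum_\pm k(f_\pm)\,\big|df_\pm(v)w_\pm-df_\pm(w)v_\pm\big|^2+R_0(v,w)\ \ge\ R_0(v,w).
$$
The tensor $R_0$ is a smooth function of the point, of the six numbers $\phi(f_\pm)$, $\sigma(f_\pm)$, $\ell(f_\pm)$, and of $\eta$, which enters through the first two derivatives of $f_\pm$. The six numbers lie in a fixed compact set on which $\phi_\pm>0$. Keep them frozen and set $\eta=0$ in this function. This changes $R_0$ by at most $C\eta$, and it produces the curvature operator with the eigenvalues (\ref{eig}), with $k$ omitted.

The first two kinds of eigenvalues are at least $\frac\e2$ and $1$ by (\ref{warp}). Since $\sigma(f_\pm)\ge\frac\e2$, the third is at least $\frac{\e^2}4$. Outside $U$ one of $f_\pm$ is less than $\omega$. The corresponding factor then exceeds $0.9$, and the third eigenvalue is at least $0.45\,\e$. Both assertions follow once $C\eta\le\frac{\e^2}8$.
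\end{proof}

We fix such an $\eta$ from now on.

\section{The Cheeger deformation}

First we recall the deformation of Cheeger \cite{Ch} and its curvature, as computed by M\"uter \cite{Mu} (see \cite{Zi} for an account). Define $\mu:T_pM_N\to\so(N)$ by $Q(\mu v,X)=g(v,X^*)$. For $t>0$ set
$$
g_t(v,w)=g(C_tv,w),\qquad C_t=(1+t\mu^*\mu)^{-1}.
$$
Equivalently, for a $Q$-orthonormal basis $\{X_i\}$ of $\so(N)$,
\begin{equation}\label{cometric}
g_t^{-1}=g^{-1}+t\sum X_i^*\otimes X_i^* .
\end{equation}
The horizontal vectors and their lengths are the same for $g$ and $g_t$, while $P$ becomes $P(1+tP)^{-1}$. Since $\mu$ maps $TM_{N'}$ into $\so(N')$ for $N'\le N$, the metric $g_t$ is again stable. M\"uter's formula states that
\begin{eqnarray}
R_t(C_t^{-1}v,C_t^{-1}w)&=&R(v,w)+\frac{t^3}4\big|[\mu v,\mu w]\big|^2\label{muter}\\
&&+\,3t\max_{|X|=1}\frac{\big(g(\nabla_vX^*,w)+\frac t2Q([\mu v,\mu w],X)\big)^2}{1+t|X^*|^2}.\nonumber
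\end{eqnarray}
The relative sign in the numerator depends on conventions and will play no role. If $v,w$ are $g$-orthonormal, then
\begin{equation}\label{area}
|C_t^{-1}v\wedge C_t^{-1}w|^2_{g_t}=1+t\big(|\mu v|^2+|\mu w|^2\big)+t^2|\mu v\wedge\mu w|^2\le(1+2t)^2 .
\end{equation}
Here we used that $\|\mu\|^2\le2$, which holds because $|X^*|^2=\phi_+^2|Xx|^2+\phi_-^2|Xy|^2\le2|X|^2$.

At a regular point let $T$ be the $2\times2$ matrix whose rows are $\phi_+x$ and $\phi_-y$, written in an orthonormal basis of $\Pi$. Identify a vector $(\dot x,\dot y)\in W$ isometrically with the $(N-2)\times2$ matrix $A$ whose columns are $\phi_+\dot x$ and $\phi_-\dot y$. For $X\in\Hom(\Pi,\Pi^\perp)$ we have $X^*=XT^{T}$. Hence $\mu A=AT$, and $P=T^{T}T$ has the same eigenvalues as
$$
\Gamma\doteqdot TT^{T}=\begin{pmatrix}\phi_+^2(1-|\zeta|^2)&\phi_+\phi_-\tau\\ \phi_+\phi_-\tau&\phi_-^2\end{pmatrix}.
$$
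By equivariance, $\mu(Z)\subset\R\xi_0$.

On the neck, Proposition \ref{initial} gives only a lower bound of order $\e^2$. The main point of the construction is that the planes responsible for this do not determine the minimum of the curvature of $g_t$.

\begin{proposition}\label{lower}
For all sufficiently large $t$, we have $K_{g_t}\ge\dfrac{\e}{20\,t^2}$.
\end{proposition}

\begin{proof}
Outside $U$, Proposition \ref{initial}, (\ref{muter}) and (\ref{area}) give $K_{g_t}\ge\frac\e4(1+2t)^{-2}$, which suffices. Consider then a sequence $t_j\to\infty$, points $p_j\in U\subset M_6$ and $g$-orthonormal vectors $v_j,w_j$ at $p_j$. Let $K_j$ be the $g_{t_j}$-curvature of the plane spanned by $C_{t_j}^{-1}v_j$ and $C_{t_j}^{-1}w_j$, and suppose that $t_j^2K_j\to L<\infty$. Since $\frac\e{20}<\frac1{64}$, it is enough to show that $L\ge\frac1{64}$.

We may assume that $(p_j,v_j,w_j)\to(p,v,w)$. By (\ref{area}), the three nonnegative terms on the right of (\ref{muter}) are bounded along the sequence, and
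\begin{equation}\label{limit}
R(v,w)\le L\,|\mu v\wedge\mu w|^2 .
\end{equation}
As $R(v,w)>0$, the vectors $\mu v$ and $\mu w$ are linearly independent. The bound on the second term gives $|[\mu v_j,\mu w_j]|=O(t_j^{-3/2})$. Since $p$ is regular, every unit $X\in\so(\Pi^\perp)$ is a limit of unit vectors $X_j$ with $X_j^*(p_j)=0$. Testing the third term with $X_j$ gives $g(\nabla_{v_j}X_j^*,w_j)=O(t_j^{-1/2})$. Therefore
\begin{equation}\label{null}
[\mu v,\mu w]=0,\qquad g(\nabla_vX^*,w)=0\quad\text{for all }X\in\so(\Pi^\perp).
\end{equation}

Let $A$ and $B$ be the $W$-components of $v$ and $w$, so that $\mu v=\alpha\xi_0+AT$ and $\mu w=\beta\xi_0+BT$. The $\Hom(\Pi,\Pi^\perp)$-component of the first equation in (\ref{null}) gives $\alpha B=\beta A$. Then $\alpha\mu w=\beta\mu v$, and so $\alpha=\beta=0$. The other two components say that $A\Gamma B^{T}$ and $A^{T}B$ are symmetric. For $X\in\so(\Pi^\perp)$ the endomorphism $\nabla X^*$ at $p$ is the isotropy action, which is zero on $Z$ and is $A\mapsto XA$ on $W$. So the second equation in (\ref{null}) says that $AB^{T}$ is symmetric.

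By (\ref{neck}), at $p$ we have $\frac12\le\phi_\pm^2\le\frac12+\eta$ and $|\phi_+^2-\phi_-^2|\le4|s|\le4\eta\tau$. Hence
$$
|\Gamma_{11}-\Gamma_{22}|\le\left(\tfrac12+5\eta\right)\tau\le2\Gamma_{12},\qquad\Gamma_{12}>0 .
$$
Thus $\Gamma$ has distinct eigenvalues, and its eigenvectors $e_1=(\cos\vartheta,\sin\vartheta)$ and $e_2=(-\sin\vartheta,\cos\vartheta)$ satisfy $\sin^22\vartheta\ge\frac12$. The projections $e_ie_i^{T}$ are linear combinations of $\Gamma$ and the identity. Consequently $(Ae_i)(Be_i)^{T}$ is symmetric, which means that $Ae_i$ and $Be_i$ are linearly dependent. We may therefore write, with unit vectors $u_1,u_2\in\Pi^\perp$,
$$
A=a_1u_1e_1^{T}+a_2u_2e_2^{T},\qquad B=b_1u_1e_1^{T}+b_2u_2e_2^{T}.
$$
Put $D=a_1b_2-a_2b_1$. Then $|A\wedge B|=|D|$, and so $0<|\mu v\wedge\mu w|\le2|D|$. The symmetry of $A^{T}B$ gives $D\langle u_1,u_2\rangle=0$, hence $u_1\perp u_2$.

The first columns of $A$ and $B$ are orthogonal projections of $v_+$ and $w_+$. Their wedge product has length $|D\sin\vartheta\cos\vartheta|$. Hence $|v_+\wedge w_+|^2\ge D^2/8$. Now (\ref{onU}) and (\ref{limit}) yield $D^2/16\le4LD^2$, as required.
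\end{proof}

Next we locate the concentration of the volume. Let $\Psi_t$ be the function $\Psi$ of $g_t$.

\begin{lemma}\label{location}
For every $t>0$, the function $\Psi_t$ attains its maximum at a point $z_0=(0,\tau_0,0)$ with $0<\tau_0<\frac12$, at which $f_+=f_->2\omega$.
\end{lemma}

\begin{proof}
We have $e^{-2\Psi_t}=\det(\Gamma^{-1}+t)=t^2+tF$, where
$$
F=\frac{\phi_+^{-2}+(1-|\zeta|^2)\phi_-^{-2}+t^{-1}\phi_+^{-2}\phi_-^{-2}}{1-\tau^2-|\zeta|^2}\ \ge\ \frac{\phi_+^{-2}+\phi_-^{-2}+t^{-1}\phi_+^{-2}\phi_-^{-2}}{1-\tau^2}.
$$
Since $\log\phi$ is concave, the last numerator is a symmetric convex function of $(f_+,f_-)$. Therefore $F\ge E(\eta\chi b)/(1-\tau^2)$, where $E=2\phi^{-2}+t^{-1}\phi^{-4}$ is decreasing. Put $b_0(\tau)=\tau-2\tau^2$. It follows that $F\ge F(0,0,0)$ where $b_0\le0$, and that $F\ge F(0,\tau,0)$ where $b_0\ge0$. So $F$ attains its minimum at $(0,\tau_0,0)$, where $\tau_0$ minimizes
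$$
h(\tau)=\log\frac{E(\eta b_0(\tau))}{E(0)}-\log(1-\tau^2),\qquad0\le\tau\le\tfrac12 .
$$
On $[0,\eta]$ we have $\e\le2\sigma\le-(\log E)'\le4\sigma\le4$. For $\tau_1=\e\eta/8$ this gives
$$
h(\tau_1)\le-\tfrac12\e\eta\tau_1+2\tau_1^2=-\frac{\e^2\eta^2}{32}<-8\omega .
$$
On the other hand $h(\tau)\ge-8\omega$ whenever $\eta b_0(\tau)\le2\omega$. Hence $\eta b_0(\tau_0)>2\omega$.
\end{proof}

Let $\cO$ be the orbit $z=z_0$. For $g_t$, as for $g$, the field $\p_s$ is the gradient of $s$ and has unit length. Let $\II_t=\frac12\mathcal L_{\p_s}g_t$ be the second fundamental form of $\Sigma=\{s=0\}$, and let $\xi$ be the $g_t$-unit vector in the direction of $\xi_0^*$.

\begin{lemma}\label{central}
For all sufficiently large $t$ and all $g_t$-unit vectors $v\in W$ along $\cO$,
$$
|\II_t(v,v)|\le\frac{4\e}t,\qquad R_t(\xi,v)\ge\frac t8,\qquad|R_t(\p_s,v,v,\xi)|\le\frac{C\e}{\sqrt t}.
$$
\end{lemma}

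\begin{proof}
We work in $M_6$. An $\Or(6)$-invariant vector field $Y$ commutes with the $X_i^*$. Hence (\ref{cometric}) implies
\begin{equation}\label{lie}
(\mathcal L_Yg_t)(v,w)=(\mathcal L_Yg)(C_tv,C_tw).
\end{equation}
On $T\cO$ the eigenvalues of $\mu^*\mu$ are $\phi_+^2(1\pm\tau_0)$ and $2\phi_+^2$, and they are at least $\frac14$. So $|C_tv|_g^2\le4/t$ for every $g_t$-unit vector $v\in T\cO$.

By Lemma \ref{location}, $\sigma(f_\pm)=\sigma_1(f_\pm)\le\e$ on $\cO$. Thus the form
$$
\tfrac12\mathcal L_{\p_s}g=\sigma(f_+)\phi_+^2g_+-\sigma(f_-)\phi_-^2g_-
$$
has operator norm at most $\e$ there. By (\ref{lie}), for $g_t$-unit vectors $v,w\in T\cO$ and a unit horizontal vector $Y$,
\begin{equation}\label{second}
|\II_t(v,w)|\le\frac{4\e}t,\qquad|\II_t(v,Y)|\le\frac{2\e}{\sqrt t}.
\end{equation}
This proves the first estimate. The second fundamental form of $\cO$ in $g$ is bounded by $C$, because $0<\tau_0<\frac12$ and the $1$-jet of $g$ is bounded. Applying (\ref{lie}) to invariant horizontal fields, we see that the second fundamental form of $\cO$ in $g_t$ is bounded by $C/t$.

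As $t\to\infty$, the invariant metric $\hat g=t\,g_t|_{\cO}$ on $\Or(6)/\Or(4)$ converges to the normal homogeneous metric defined by $Q$. In that metric the plane spanned by $\xi_0$ and a unit $X\in\Hom(\Pi,\Pi^\perp)$ has curvature at least $\frac14|[\xi_0,X]|^2=\frac14$. The Gauss equation for $\cO$ now gives the second estimate.

By the Codazzi equation for $\Sigma$,
$$
|R_t(\p_s,v,v,\xi)|=\big|(\nabla^\Sigma_\xi\II_t)(v,v)-(\nabla^\Sigma_v\II_t)(\xi,v)\big| .
$$
All the vectors on the right are tangent to $\cO$. Replacing $\nabla^\Sigma\II_t$ by $\nabla^\cO(\II_t|_\cO)$ produces terms in which $\II_t$ is evaluated on the second fundamental form of $\cO$ in $\Sigma$. By (\ref{second}) they are at most $C\e t^{-3/2}$. The invariant tensor $\II_t|_\cO$ has $\hat g$-norm at most $C\e t^{-2}$. On the finite dimensional space of invariant tensors, covariant differentiation is a linear map which depends continuously on the invariant metric $\hat g$. Hence $|\nabla^\cO(\II_t|_\cO)|_{\hat g}\le C\e t^{-2}$ for large $t$. A $g_t$-unit vector has $\hat g$-length $\sqrt t$, and the third estimate follows.
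\end{proof}

\section{Lowering the curvature along one orbit}

In view of Lemma \ref{riccati}, it remains to make $R(\p_s,v)$ small for $v\in W$ along $\cO$. We first do this for the $2$-jet of the metric. We then localize with a logarithmic cutoff, as in the proof by B\"ar and Hanke \cite{BH} of Gromov's local flexibility lemma. In this section $g$ denotes a general stable metric, and $\Psi$, $\II$ and $\xi$ refer to it.

\begin{proposition}\label{flatten}
Let $g$ be a stable metric with $K\ge\kappa>0$, and let $\Psi$ attain its maximum at $z_0=(0,\tau_0,0)$. Assume that along the corresponding orbit $\cO$ the gradient of $s$ is $\p_s$ and has unit length. Assume further that there are constants $a,\gamma\ge0$ such that, for all unit vectors $v\in W$ along $\cO$,
\begin{equation}\label{hyp}
|\II(v,v)|\le a,\qquad R(\p_s,v,v,\xi)^2\le\gamma\,\big(R(\xi,v)-\kappa\big).
\end{equation}
Then for every $\kappa'\in(0,\kappa)$ there is a stable metric $\tilde g\le2g$ which equals $g$ at the points of $\cO$ and has $K_{\tilde g}>\kappa'$. Its function $\widetilde\Psi$ has a unique and nondegenerate maximum at $z_0$, and
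$$
-\widetilde\Psi_{ss}(z_0)\le2(\kappa+\gamma+a^2).
$$
\end{proposition}

\begin{proof}
Along $\cO$ define a symmetric form on $W$ by $B(v,v)=(\kappa+\gamma)|v|^2-R(\p_s,v)$. In terms of $(\dot x,\dot y)$ it is given by a $2\times2$ matrix which does not depend on $N$. Extend $B$ to the regular set by the same matrix, and by zero on $Z$. Let $g_Z$ be the form which equals $g$ on $Z$ and vanishes on $W$. With $z'=(\tau-\tau_0,\zeta)$ and a constant $\Lambda>0$, put
$$
h=-s^2(B+\Lambda g_Z)-\Lambda|z'|^2g .
$$
This tensor is $\Or(N)\times\Or(d)$-invariant and compatible with the inclusions $M_N\subset M_{N+1}$. Near $\cO$ the form $g+h$ is a metric, with the same $1$-jet as $g$ along $\cO$. By (\ref{jet}) its curvature on $\cO$ is
\begin{equation}\label{new}
R_{g+h}(v,w)=R(v,w)+B(\iota_{ds},\iota_{ds})+\Lambda\Big(g_Z(\iota_{ds},\iota_{ds})+\sum_j|\iota_{dz'_j}|^2\Big).
\end{equation}

We claim that (\ref{new}) is at least $\kappa$ on every plane on which the coefficient of $\Lambda$ vanishes. Such a plane lies in $\ker dz'=\R\p_s\oplus T\cO$. If it is tangent to $\cO$, then $\iota_{ds}=0$ and its curvature is unchanged. Otherwise $\iota_{ds}$ is a nonzero vector in $W$. The plane then has an orthonormal basis
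$$
v\in W,\qquad w=c_1\p_s+c_2\xi+v',\quad\text{with }v'\in W,\ v'\perp v .
$$
The element $-1\in\Or(\Pi^\perp)$ acts as $1$ on $Z$ and as $-1$ on $W$. So the components of $R$ with one argument in $Z$ and three in $W$ vanish, and
$$
R_{g+h}(v,w)-\kappa=\gamma c_1^2+2c_1c_2R(\p_s,v,v,\xi)+c_2^2\big(R(\xi,v)-\kappa\big)+\big(R(v',v)-\kappa|v'|^2\big).
$$
This is nonnegative by (\ref{hyp}), which proves the claim. By compactness we can now fix $\Lambda$ so large that $K_{g+h}>\kappa'$ on all planes at the points of $\cO$.

Put $\rho=|z-z_0|$. Choose a smooth $\psi:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For small $\nu>0$ let
$$
\psi_\nu=\psi\left(\frac{\log\rho}{\log\nu}\right),\qquad g_\nu=g+\psi_\nu h .
$$
Then $g_\nu$ is a stable metric, equal to $g$ for $\rho\ge\nu$ and to $g+h$ for $\rho\le\nu^2$. We have $h=O(\rho^2)$, $\nabla h=O(\rho)$ and $\rho|\nabla\psi_\nu|+\rho^2|\nabla^2\psi_\nu|=O(1/|\log\nu|)$. Hence, as $\nu\to0$, we have $g_\nu\to g$ in $C^1$, and
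$$
R_{g_\nu}=(1-\psi_\nu)R_g+\psi_\nu R_{g+h}+o(1)
$$
uniformly on $\{\rho\le\nu\}\subset M_6$. So $K_{g_\nu}>\kappa'$ for small $\nu$.

The functions $\Psi_g$ and $\Psi_{g+h}$ have the same value at $z_0$, and both are critical there. Their Hessians at $z_0$ are negative definite by Lemma \ref{riccati}. Since
$$
\Psi_{g_\nu}=(1-\psi_\nu)\Psi_g+\psi_\nu\Psi_{g+h}+O(\rho^4)
$$
uniformly in $\nu$, the point $z_0$ is still a global maximum point of $\Psi_{g_\nu}$ for small $\nu$, and it is nondegenerate. Moreover $R_{g+h}(\p_s,v)=\kappa+\gamma$ for unit $v\in W$, so Lemma \ref{riccati} gives $-(\Psi_{g_\nu})_{ss}(z_0)\le2(\kappa+\gamma+a^2)$.

To make the maximum unique, let $G(p)$ be the Gram matrix of the two $\R^N$-components of $p$, and let $G_0$ be its value on $\cO$. Since $\tr G_0=1$, we have $G=G_0$ exactly on $\cO$. Take $\tilde g=(1-\nu'|G-G_0|^4)\,g_\nu$ with $\nu'>0$ small. This keeps $K>\kappa'$, leaves the $2$-jet along $\cO$ unchanged, and strictly decreases $\Psi$ off $\cO$.
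\end{proof}

\section{The proof of Theorem \ref{main}}

Each manifold in the theorem has the form $M_N/H_N$, with $H_N$ as in Section 2 and $d\le\max(q,4)$. For $\mathbb KP^m$, write $\mathbb K^{m+1}=\mathbb K^j\oplus\mathbb K^i\oplus\mathbb K^j$ with $i\in\{0,1\}$. For a space form $S^n/H$, write the representation $\R^{n+1}$ as $V\oplus V_0\oplus V$, where $V_0$ contains each irreducible representation at most once, so that $\dim V_0\le|H|$. As only finitely many values of $d$ occur, we may fix one of them. In all cases $n=2N+O(1)$.

Given $\e$, take the metric $g$ of Section 3. Choose $t\ge1$ so large that Proposition \ref{lower} and Lemma \ref{central} hold, and put $\kappa=\e/(20t^2)$. Then $R_t(\xi,v)-\kappa\ge t/16$ for unit $v\in W$ along $\cO$. By Lemmas \ref{location} and \ref{central}, the metric $g_t$ satisfies the hypotheses of Proposition \ref{flatten} with $a=4\e/t$ and $\gamma=C\e^2/t^2$. Therefore
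$$
\gamma+a^2\le C\e\,\kappa .
$$
Let $\tilde g$ be the metric which that proposition provides for $\kappa'=(1-\e)\kappa$. All these choices are independent of $N$.

By Lemma \ref{stable} the metric $\kappa'\tilde g$ has $K\ge1$ on every $M_N$. By O'Neill's formula so does the induced metric on $M_N/H_N$. Its curvature is bounded above independently of $N$. For finite $H_N$ this is again Lemma \ref{stable}. In the other cases a $\mathbb K$-unitary map moves any tangent plane into the totally geodesic submanifold $M_{24}/H_{24}$. Since $\tilde g\le2g_t\le2g$, the diameter is at most $C\sqrt\e$. Finally, Lemma \ref{laplace} gives
$$
\limsup_{N\to\infty}\frac{\lambda_1(M_N/H_N,\kappa'\tilde g)}{n}\le\frac{\kappa+\gamma+a^2}{\kappa'}\le\frac{1+C\e}{1-\e}.
$$
For finite groups the Rayleigh quotient of $s$ does not depend on $H_N$, so the estimate is uniform in the choice of the space form. Since $C$ depends only on $d$, Theorem \ref{main} follows by taking $\e$ small and then $N$ large.

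Corollary \ref{cor1} follows by applying the theorem to $\R P^n$ and to $\mathbb CP^m$, since $c(n)\ge1$. The first assertion of Corollary \ref{cor2} holds because $\lambda_1(\R P^n,g_{\rm can})=2(n+1)$. For the second, pull back a first eigenfunction of $g$ by an $L$-Lipschitz map which preserves the normalized volume. This gives $2(n+1)\le L^2\lambda_1(g)\le L^2(1+\delta)n$.

\begin{remark}
The parameters above are chosen by compactness, so the proof gives neither a rate for the convergence $c(n)\to1$ nor an explicit dimension in which $c(n)<2$. It also does not decide whether $K\ge1$ implies $\lambda_k(M^n)\ge\lambda_k(S^n)$ for every $k$.
\end{remark}

\end{document}
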